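# Sparsifying monadically stable graphs in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the sparsification conjecture: every monadically stable graph class is a first-order transduction of a nowhere dense class. For a graph with $n$ vertices and $m$ edges, the sparse preimage has size $O(n^{1+\varepsilon})$ and can be computed in time $O(\min\{n^2,(n+m)n^\varepsilon\})$. Dreier, Gajarský and Pilipczuk gave an $O(n^4)$ algorithm under the additional assumption of inherently linear neighborhood complexity. Under that assumption, our output has all the properties asserted in their theorem. We also prove the existential positive sparsification conjecture of Mählmann and Siebertz.

## 1. Introduction

Graphs may carry vertex colors from a fixed finite set. A *simple interpretation* defines a new vertex set and edge relation by first-order formulas $\nu(x)$ and $\psi(x,y)$. A *transduction* makes a bounded number of copies of a graph, colors them arbitrarily, and applies a simple interpretation. A class of finite graphs

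- is *monadically stable* if it does not transduce all half-graphs;
- is *nowhere dense* if for every $r$ it excludes the $r$-subdivision of some clique as a subgraph;
- has *inherently linear neighborhood complexity* if, in every class transducible from it, vertices have only $O(|A|)$ different neighborhoods in any nonempty set $A$.

### Previous results

Dreier, Gajarský and Pilipczuk [DGP] proved the following.

> **Theorem [DGP].** Let $\mathcal C$ be monadically stable with inherently linear neighborhood complexity. There are a bounded expansion class $\mathcal D$ transducible from $\mathcal C$, a simple interpretation $I$, and an $O(n^4)$ algorithm that, given $G\in\mathcal C$, computes $H\in\mathcal D$ with $I(H)=G$.

The *sparsification conjecture* (see [O, MS]) says that every monadically stable class is a transduction of a nowhere dense class. The theorem above is the most general of the solved cases listed in [MS]. It subsumes the earlier cases of bounded clique-width [NOPRS] and bounded twin-width [GPT].

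For arbitrary monadically stable classes, Braunfeld, Nešetřil, Ossona de Mendez and Siebertz [BNOS] obtained *almost* nowhere dense preimages, and [DGP] compute such preimages in time $O(n^{4+\varepsilon})$. Almost nowhere dense classes can contain arbitrarily large cliques.

First-order model checking is fixed-parameter tractable on monadically stable classes [DEM+]. The best bound known to us is $O(n^{3+\varepsilon})$, which holds even on monadically dependent classes [DMT].

### New results

**Theorem 1.** Let $\mathcal C$ be any monadically stable graph class. There are a simple interpretation $I$ and a map $G\mapsto H(G)$ to colored graphs such that $I(H(G))=G$ for all $G\in\mathcal C$, and the following hold.

1. The class $\mathcal D=\{H(G):G\in\mathcal C\}$ is nowhere dense.
2. For every $\varepsilon>0$, the graph $H(G)$ has $O(n^{1+\varepsilon})$ vertices and edges, and can be computed deterministically in time $O(\min\{n^2,(n+m)n^\varepsilon\})$.
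3. If $\mathcal C$ has inherently linear neighborhood complexity, then $\mathcal D$ has bounded expansion and is transducible from $\mathcal C$.

Nowhere dense classes are monadically stable, so the hypothesis cannot be weakened. Together with facts (F1) and (F3) below, the theorem has two immediate consequences.

**Corollary 2.** A graph class is monadically stable if and only if it is a transduction of a nowhere dense class.

**Corollary 3.** On a monadically stable class, every fixed first-order sentence can be decided in time $O(\min\{n^2,(n+m)n^\varepsilon\})$. After preprocessing in this time, the answers to a fixed first-order query can be tested in constant time and enumerated with constant delay.

The method also proves the existential positive sparsification conjecture of [MS], where the converse implication is established. A *co-matching* has vertices $a_i,b_i$, with $a_i$ adjacent to $b_j$ exactly when $i\ne j$. Edges within each side are ignored.

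**Theorem 4.** Every monadically stable class of reflexive graphs that excludes some co-matching is an existential positive transduction of a nowhere dense class of reflexive graphs.

The formulas used by our algorithm depend on $\mathcal C$ and come from compactness, so we give no bounds on the constants. Transducibility of $\mathcal D$ from $\mathcal C$ is claimed only in part 3. That part uses the structural content of [DGP], and the other parts are independent of it.

### Approach

The vertices of $H(G)$ are *imaginaries*, that is, classes of tuples under definable equivalence relations. Arbitrary imaginaries destroy sparsity, since pairs of vertices already form a subdivided clique. We single out the *thin* imaginaries, which behave like single vertices with respect to forking.

Graphs built from thin relations are nowhere dense (Section 3). Forking is connectivity through thin pairs (Section 4). It follows that thin relations define the original edges (Section 5). The algorithm then merges sparsifications of blocks of the adjacency matrix, sparsifying again after every merge (Section 6).

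## 2. Preliminaries

### Facts about sparse graphs

**(F1)** Nowhere dense classes are monadically stable [PZ, AA].

**(F2)** Fix a nowhere dense class, a formula $\psi(x,\bar y)$ and $\varepsilon>0$. For $K$ in the class and nonempty $A\subseteq V(K)$, there are $O(|A|^{1+\varepsilon})$ sets of the form $\{\bar a\in A^{|\bar y|}:K\models\psi(v,\bar a)\}$ with $v\in V(K)$ [PST].

**(F3)** Fix a nowhere dense class, a formula and $\varepsilon>0$. After $O(N^{1+\varepsilon})$ preprocessing of an $N$-vertex member on a RAM, the satisfying tuples can be tested in constant time and enumerated with constant delay [SSV].

**(F4)** A class that is transducible from a bounded expansion class and excludes some $K_{t,t}$ as a subgraph has bounded expansion. Indeed, bounded merge-width includes bounded expansion, is preserved by transductions, and coincides with bounded expansion on biclique-free classes [DT].

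**(F5)** Bounded expansion classes have bounded degeneracy and bounded star chromatic number. Bounded expansion is preserved by taking subgraphs, blowing up vertices into cliques of bounded size, and adding boundedly many universal vertices [NO].

### Schemes and grids

Unless parameters are mentioned, *definable* means definable without parameters. A *sort* is a quotient $V^k/{\sim}$ by a definable equivalence relation, and its elements are *imaginaries*. Finite products of sorts are sorts, so a finite tuple of imaginaries is an imaginary. A *definable set* is a definable subset of a sort.

A *$t$-grid* in $X\subseteq V^k/{\sim}$ consists of a partition $[k]=J\sqcup J'$ and tuples $u_1,\dots,u_t\in V^J$ and $v_1,\dots,v_t\in V^{J'}$ such that the $t^2$ classes $[u_iv_j]$ are distinct elements of $X$. We call $X$ *grid-free* in a graph, or on a class, if for some $t$ it has no $t$-grid there.

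For fixed $t$, having no $t$-grid is a first-order property. Definable subsets of a grid-free set are grid-free, and so is the graph of a definable function on a grid-free set.

A *scheme* $H$ consists of definable sets $X_1,\dots,X_s$, definable relations $R_{ij}\subseteq X_i\times X_j$, and finitely many definable subsets of the $X_i$ serving as colors. It turns a graph $G$ into a colored graph $H(G)$. The vertex set is the disjoint union of the $X_i$, each of which is also a color. The edges are the pairs in the $R_{ij}$, with directions and loops ignored. The scheme is *grid-free* if all $X_i$ and $R_{ij}$ are.

If $G$ is obtained from $K$ by a simple interpretation, a scheme on $G$ can be *pulled back* to a scheme on $K$ with the same output. Its sets consist of the same classes of tuples, so pulling back preserves grid-freeness.

### Stability

A *model of $\mathcal C$* is a structure satisfying all sentences true throughout $\mathcal C$. A sentence true in some model of $\mathcal C$ is therefore true in some member of $\mathcal C$.

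We work in a monster model $\mathbb M$ of $\mathcal C$, together with its imaginaries. Sets of parameters are small. *Closed* means algebraically closed among the imaginaries, and models are taken to include their imaginaries. If $\mathbb M$ is finite, everything is algebraic and our statements about $\mathbb M$ are trivial.

Write $a\equiv_Bb$ for equality of types over $B$, and $A\perp_BA'$ for forking independence. We use the following standard facts about stable theories [P, TZ].

- Independence satisfies symmetry, monotonicity, transitivity, extension and finite character. Also, $e\perp_Be$ if and only if $e\in\operatorname{acl}(B)$. A type finitely satisfiable in $B$ does not fork over $B$.
- A type $\operatorname{tp}(a/B)$ over a closed set has a unique global nonforking extension. This extension is the average type of each Morley sequence of $\operatorname{tp}(a/B)$.
- For closed $B$, the canonical base $C=\operatorname{Cb}(a/B)\subseteq B$ satisfies $a\perp_CB$ and is definable from each such Morley sequence.
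- The product $\otimes$ of global types is associative and commutative.

The next lemma is known. The dichotomy goes back to Baldwin and Shelah [BS] (see also [BL]), and the reduction of stability to single variables is in Simon [S]. We include a proof from the definition for classes of finite graphs.

**Lemma 5.** If $\mathcal C$ is monadically stable, then $\mathbb M$ is stable. Moreover, if $A\perp_BA'$ and $c$ is a vertex, then $Ac\perp_BA'$ or $A\perp_BA'c$.

*Proof.* No formula in two vertex variables, even with parameters, has the order property. Otherwise its arbitrarily long ladders occur in members of $\mathcal C$, and marking the parameters gives a transduction of all half-graphs.

Suppose $\mathbb M$ is unstable. Then some formula $\varphi(x;\bar y)$ with $x$ a single vertex variable has the order property. This gives an indiscernible sequence of vertices $I_1+I_2$, with both parts ordered like $\mathbb Q$, and a tuple $\bar b$ over which the parts are mutually indiscernible but $I_1+I_2$ is not indiscernible.

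Take the least $j$ such that $I_1+I_2$ is not indiscernible over $b_1\dots b_j$. Some formula $\psi(x_1,\dots,x_l,b_j)$ over $b_{<j}$ is nonconstant on increasing tuples. Its value depends only on the number of entries in $I_1$, so it changes between $s-1$ and $s$ for some $s$. Fix $s-1$ entries in $I_1$ and $l-s$ in $I_2$. The interval between them is indiscernible over these entries and $b_{<j}$, and $\psi$ with $b_j$ cuts it into two infinite parts. Thus a formula in two vertex variables has the order property, a contradiction.

Now suppose the dichotomy fails. By extension, we may replace $B$ by a model $M$ independent from $AA'c$ over $B$, and replace $A,A'$ by independent sets of vertices that define them. By finite character, we may take these sets finite.

Choose a minimal $F\subseteq A\cup A'$ with $c\perp_{MF}AA'$. Since the dichotomy fails, there are $a\in F\setminus A'$ and $b\in F\setminus A$. Put $D=M\cup(F\setminus\{a,b\})$. Then $a\perp_Db$, while minimality gives $c\not\perp_{Da}b$ and $c\not\perp_{Db}a$. Passing again to an independent model, we may assume
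$$a\perp_Mb,\qquad ac\not\perp_Mb,\qquad a\not\perp_Mbc.$$

For $t\ge3$, take copies $a_1,\dots,a_t$ of $a$ and $b_1,\dots,b_t$ of $b$ over $M$, jointly independent over $M$. Choose $c_{ij}$ with $a_ib_jc_{ij}\equiv_Mabc$, independent from all these copies over $Ma_ib_j$. The type of $a_kb_lc_{ij}$ over $M$ depends only on which of $k=i$ and $l=j$ hold. If exactly one holds, it differs from $\operatorname{tp}(abc/M)$. Choose a formula $\alpha\in\operatorname{tp}(abc/M)$, independent of $t$, that fails in these two cases.

In the matrix $(\alpha(a_k,b_l,c_{ij}))_{k,l}$, row $i$ has exactly one true entry, and every other row has $0$ or $t-1$. The same holds for column $j$. After marking the parameters, the $a_k$ and the $b_l$, a fixed formula therefore recovers $(a_i,b_j)$ from $c_{ij}$. This finite pattern occurs in $\mathcal C$ for every $t$. Marking the $c_{ij}$ with $i\le j$ transduces all half-graphs, a contradiction. ∎

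From now on, $\mathcal C$ is monadically stable.

### Local types

Let $\varphi(x;y)$ be a formula with $x$ ranging over a definable set $X$. Let $S_\varphi$ be the compact space of global $\varphi$-types of elements of $X$. We view a point $q$ as the set $\{b:\varphi(x;b)\in q\}$. Thus $S_\varphi$ is the closure of $\{\varphi(a;\mathbb M):a\in X\}$ in the product topology.

By stability, these sets are uniformly definable with parameters. We identify each with its canonical parameter, which is an imaginary. Also by stability, the Cantor–Bendixson rank $\operatorname{rk}$ on $S_\varphi$ is bounded by an integer [P, Chapter 1].

For closed $C$, let $q_\varphi(a/C)\in C$ be the $\varphi$-part of the global nonforking extension of $\operatorname{tp}(a/C)$. If $a\perp_Cb$, then $\varphi(a;b)$ holds if and only if $b\in q_\varphi(a/C)$.

**Lemma 6.** Let $q\in S_\varphi$ and let $C$ be closed. All Morley sequences of $\operatorname{tp}(q/C)$ converge to the same point $q^C\in S_\varphi\cap C$. Moreover:

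1. If $q\perp_Cb$, then $b\in q$ if and only if $b\in q^C$.
2. If $q\in C$, then $q^C=q$. Otherwise $\operatorname{rk}q^C>\operatorname{rk}q$.
3. If $C^+\supseteq C$ is closed, then $q_\varphi(a/C^+)^C=q_\varphi(a/C)$.

*Proof.* Let $(q_k)$ be such a sequence. For each $b$, the truth value of $b\in q_k$ is eventually the one given by the global nonforking extension of $\operatorname{tp}(q/C)$. This proves convergence and (1). The limit is invariant over $C$, so it lies in $C$. If $q\notin C$, the $q_k$ are distinct conjugates of $q$ and have its rank, which gives (2).

For (3), fix $b$. Conjugating $aC^+$ over $C$ changes neither side, so assume $aC^+\perp_Cb$. Then $b$ belongs to either side exactly when $\varphi(a;b)$ holds. ∎

## 3. Thin imaginaries

**Definition.** A set $C$ of imaginaries is *thin* if, whenever $A\perp_BA'$, we have $AC\perp_BA'$ or $A\perp_BA'C$. An element or tuple is thin if its set of entries is.

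Vertices are thin by Lemma 5. Subsets, conjugates and algebraic closures of thin sets are thin. Given $A\perp_BA'$ and a family of thin sets, we can *distribute* the family, adding each member to one of the two sides while keeping independence. For infinite families this uses finite character.

**Lemma 7.**

1. If $C$ is thin, $A\not\perp_BC$ and $C\not\perp_BA'$, then $A\not\perp_BA'$.
2. If $D$ is a model or a set of thin elements, then $A\perp_BA'$ implies $A\perp_{BD}A'$.
3. If $D$ is a set of thin elements and $A\perp_Bd$ for every $d\in D$, then $A\perp_BD$.
4. Let $B$ be closed, $C,C'$ thin, $e\in C\setminus B$ and $e'\in C'\setminus B$. If $e\perp_Be'$, then $C\perp_BC'$. In particular, any two elements of $C\setminus B$ fork over $B$.
5. If $c$ is a thin element and $B$ is closed, then $\operatorname{Cb}(c/B)$ is thin.
6. If a finite tuple of thin elements is not thin, there are a thin closed set $C$ and two entries $e,e'\notin C$ with $e\perp_Ce'$.

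*Proof.* Item (1) is immediate from the definition.

(2) Distribute the elements of $D$, or its vertices if $D$ is a model, and then move them into the base.

(3) For $d_1,\dots,d_k\in D$, item (2) gives $A\perp_{Bd_1\dots d_{i-1}}d_i$ for each $i$. Apply transitivity and finite character.

(4) Distribute $C$ and $C'$ over $e\perp_Be'$. The set $C$ cannot go to the side of $e'$, since this would give $e\perp_Be$. Likewise $C'$ cannot go to the side of $e$. For the last assertion, take $C'=C$.

(5) Suppose $A\perp_DA'$. Take a Morley sequence $(c_k)$ over $BDAA'$ of the global nonforking extension of $\operatorname{tp}(c/B)$. Its members are thin and have the same type over $DAA'$. By symmetry, assume $c_k\perp_{DA}A'$ for all $k$. By (3), the whole sequence is independent from $A'$ over $DA$. So is the canonical base, which can therefore be added to the side of $A$.

(6) Take $A\perp_BA'$, with $B$ closed, witnessing that the tuple is not thin. Distribute its entries. Each side receives an entry outside $B$, for otherwise the whole tuple could be added to the other side. So there are entries $e,e'\notin B$ with $e\perp_Be'$. Put $C=\operatorname{acl}(\operatorname{Cb}(e/B))\subseteq B$. It is thin by (5), and $e\perp_Ce'$ by transitivity. ∎

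**Lemma 8.** An imaginary is thin if and only if it belongs to a definable set that is grid-free in $\mathbb M$.

*Proof.* Let $e$ belong to a grid-free set $X$, and let $A\perp_BA'$ with $B$ closed. Distribute the coordinates of a representative of $e$. This gives $e=[uv]$ with $Au\perp_BA'v$. If $e$ lies in $\operatorname{acl}(Bu)$ or $\operatorname{acl}(Bv)$, it can be added to that side.

Otherwise, take infinitely many copies $u_i$ of $u$ and $v_j$ of $v$ over $B$, jointly independent over $B$. Then $u_iv_j\equiv_Buv$, so $e_{ij}=[u_iv_j]$ lies in $X\setminus\operatorname{acl}(Bv_j)$. For $i\ne i'$ we have $e_{ij}\perp_{Bv_j}e_{i'j'}$, and hence $e_{ij}\ne e_{i'j'}$. The case $j\ne j'$ is symmetric. This is an infinite grid in $X$, a contradiction.

Conversely, suppose every definable set containing $e$ has arbitrarily large grids. These sets are closed under finite intersections, so one partition of the coordinates works for all of them. Ramsey's theorem and compactness give mutually indiscernible sequences $(u_i)$ and $(v_j)$, indexed by $\omega+\omega$, such that the $e_{ij}=[u_iv_j]$ are distinct conjugates of $e$.

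Let $B=\{u_i,v_i:i<\omega\}$. By finite satisfiability, $u_\omega\perp_Bv_\omega$. If $e_{\omega\omega}$ were thin, it would lie in $\operatorname{acl}(Bu_\omega)$ or $\operatorname{acl}(Bv_\omega)$. But its row and its column supply infinitely many conjugates over these sets. ∎

**Lemma 9.** If a scheme $H$ is grid-free on $\mathcal C$, then $H(\mathcal C)$ is nowhere dense.

*Proof.* Suppose not. By Ramsey's theorem and compactness, for some $r$ and some monster model $\mathbb M$ of $\mathcal C$, the graph $H(\mathbb M)$ contains an $r$-subdivided clique whose principal vertices $(e_i)_{i<\omega_1}$ form an indiscernible sequence.

The set $B=\operatorname{acl}(e_i:i<\omega)$ is countable. By finite satisfiability, $e_i\perp_Be_j$ for $\omega\le i<j$. The subdivision contains uncountably many disjoint paths joining such pairs, so one of them avoids $B$. By Lemma 8, consecutive vertices on this path form thin pairs. They fork over $B$ by Lemma 7(4). Hence the endpoints fork over $B$ by Lemma 7(1), a contradiction. ∎

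## 4. Forking is connectivity

Let $\Gamma$ be the graph on all thin imaginaries in which $e,e'$ are adjacent when $\{e,e'\}$ is thin. Every vertex has a loop.

Forking has been described through connectivity for nowhere dense graphs [I], and through flips for monadically stable graphs [PT]. Here the single graph $\Gamma$ works over every base.

**Proposition 10.** Let $B$ be closed and let $a,b$ be thin elements. Then $a\not\perp_Bb$ if and only if some walk from $a$ to $b$ in $\Gamma$ avoids $B$.

*Proof.* A walk implies forking by Lemma 7(4) and 7(1).

Suppose $a\not\perp_Bb$. Choose a model $M\supseteq B$ with $M\perp_Bab$. Then $a\not\perp_Mb$, so $a,b\notin M$. We find a walk avoiding $M$.

By stationarity, there are a formula $\varphi(x,y,\bar z)$ and a tuple $\bar m$ of vertices of $M$ with the following property. The statement $\varphi(a,b,\bar m)$ holds, but $\varphi(a^*,b^*,\bar m)$ fails whenever $a^*\equiv_Ma$, $b^*\equiv_Mb$ and $a^*\perp_Mb^*$.

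For a set $J$ of indices of $\bar m$, let $\varphi_J$ be $\varphi$ with its variables partitioned as $(x\bar z_J;y\bar z_{J^c})$. Let the integer $N$ exceed all ranks in the local type spaces of all partitions of $\varphi$. For thin closed $C$, put
$$J(C)=\{i:m_i\not\perp_Ca\},\qquad \lambda(C)=q_{\varphi_{J(C)}}(a\bar m_{J(C)}/C),$$
$$w(C)=N|J(C)|+\operatorname{rk}\lambda(C).$$
Define $\lambda'(C)$ and $w'(C)$ in the same way, exchanging the roles of $a$ and $b$. Finally, put
$$e(C)=(\lambda(C),\lambda'(C))\in C,\qquad h(C)=w(C)-w'(C).$$

By Lemma 7(1) and 7(3), for every set $D$ of thin elements,
$$a\perp_Cd\ \text{ for all }d\in D\quad\Longrightarrow\quad a\bar m_{J(C)}\perp_CD.\tag{1}$$

**Claim A.** If $C,C'$ are thin and closed and $a\perp_CC'$, then $w(C)\le w(C')$. Equality implies $\lambda(C)=\lambda(C')$.

If $a\perp_{C'}m_i$, then $a\perp_{CC'}m_i$ by Lemma 7(2), and so $a\perp_Cm_i$. Thus $J(C)\subseteq J(C')$. A strict inclusion gives $w(C)<w(C')$. If both sets equal $J$, then (1) gives $a\bar m_J\perp_CC'$. Hence $\lambda(C)=q_{\varphi_J}(a\bar m_J/\operatorname{acl}(CC'))$. By Lemma 6(3), $\lambda(C')=\lambda(C)^{C'}$, and Lemma 6(2) proves the claim.

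**Claim B.** If $C$ is thin and closed and $a\perp_Cb$, then $e(C)\notin M$.

Choose $a'b'\equiv_Mab$ with $a'b'\perp_MabC$. If $a'\perp_Cb'$, then Lemma 7(2) gives $a'\perp_{MC}b'$, and hence $a'\perp_Mb'$, which is false. So $a'\not\perp_Cb'$. By Lemma 7(1), we cannot have both $a\not\perp_Cb'$ and $a'\not\perp_Cb$. By symmetry, assume $a\perp_Cb'$.

With $J=J(C)$, implication (1) gives $a\bar m_J\perp_Cbb'\bar m_{J^c}$. Now $\varphi(a,b,\bar m)$ holds and $\varphi(a,b',\bar m)$ fails. So $\lambda(C)$ contains $b\bar m_{J^c}$ but not $b'\bar m_{J^c}$. These tuples are conjugate over $M$. Hence $\lambda(C)\notin M$, proving the claim.

Call a pair $(A,A')$ of thin closed sets *aligned* if
$$a\perp_AA'b\qquad\text{and}\qquad aA\perp_{A'}b.$$
For such a pair, Claim A and its mirror image give $h(A)\le h(A')$, with equality only if $e(A)=e(A')$. Claim B gives $e(A),e(A')\notin M$. We show by induction on $h(A')-h(A)$ that a walk avoiding $M$ joins $e(A)$ to $e(A')$.

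If they are equal or adjacent, we are done. Otherwise, Lemma 7(6) and 7(4) give a thin closed set $C$ containing neither of them, with $A\perp_CA'$. Conjugating $C$ over $AA'$, assume also $C\perp_{AA'}ab$. Transitivity gives
$$a\perp_AA'bC,\qquad b\perp_{A'}AaC.$$
The second relation and $A\perp_CA'$ give $A\perp_CA'b$. The first then gives $aA\perp_CA'b$. Therefore both $(A,C)$ and $(C,A')$ are aligned.

Since $e(C)\in C$, it differs from $e(A)$ and $e(A')$. Thus $h(A)<h(C)<h(A')$. Apply the induction hypothesis to both pairs and concatenate the walks.

Finally, $(\operatorname{acl}(a),\operatorname{acl}(b))$ is aligned, $a$ is adjacent to $e(\operatorname{acl}(a))$, and $b$ is adjacent to $e(\operatorname{acl}(b))$. ∎

## 5. Recovering the edges from thin relations

A *sparse formula* is built from grid-free definable relations using Boolean connectives and quantifiers ranging over grid-free definable sets. For possibly infinite tuples of thin elements, write $\bar a\approx\bar b$ if they satisfy the same sparse formulas. Clearly $\bar a\equiv\bar b$ implies $\bar a\approx\bar b$. We need two further properties.

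**(E1)** If $\bar a\approx\bar b$ and the whole tuple $\bar a$ is thin, then $\bar a\equiv\bar b$. Indeed, by Lemma 8, any formula true of a finite subtuple can be intersected with a grid-free relation containing that subtuple. In particular, $\approx$ preserves equality and $\Gamma$-adjacency between entries, in both directions.

**(E2)** If $\bar a\approx\bar b$ and $\bar c$ is a tuple of thin elements, then $\bar a\bar c\approx\bar b\bar d$ for some $\bar d$. Each entry of $\bar c$ lies in a set over which sparse formulas may quantify. So the conditions on $\bar d$ are finitely satisfiable, and saturation applies.

**Proposition 11.** If $X_1,\dots,X_r$ are grid-free in $\mathbb M$, every definable relation on $X_1\times\dots\times X_r$ is defined in $\mathbb M$ by a sparse formula.

*Proof.* By compactness, it suffices to show that $\bar a\approx\bar a'$ implies $\bar a\equiv\bar a'$ for all $r$-tuples of thin elements. We use induction on $r$. The case $r=1$ is (E1).

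Suppose $\bar a\approx\bar a'$ but a formula $\chi$ distinguishes them. Choose grid-free sets $X_i$ containing $a_i$, and hence $a_i'$. Let $S_i$ be the local type space of $\chi$ with object variable $x_i\in X_i$. Its points are thin by Lemmas 8 and 7(5).

*Extending $\chi$ to local types.* Given $q_i\in S_i$, choose global types $p_i$ on $X_i$ with local parts $q_i$. Let $\hat\chi(q_1,\dots,q_r)$ be the truth value of $\chi$ in $p_1\otimes\dots\otimes p_r$. By commutativity, for each $k$,
$$\hat\chi(\bar q)\text{ is true}\iff\text{the formula “}\bar y\in q_k\text{” belongs to }\bigotimes_{i\ne k}p_i.\tag{2}$$
So $\hat\chi$ does not depend on the choices, and it is invariant under automorphisms.

Let $\bar f$ be a tuple of points of the spaces $S_i$ with $i\ne k$, and let $C$ be closed. Then
$$q_k\perp_C\bar f\quad\Longrightarrow\quad\hat\chi(\bar f,q_k)=\hat\chi(\bar f,q_k^C).\tag{3}$$
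To see this, take a Morley sequence $(s_j)$ of $\operatorname{tp}(q_k/C)$ independent from $\bar f$ over $C$. Invariance gives $\hat\chi(\bar f,s_j)=\hat\chi(\bar f,q_k)$. Let $\bar b$ realize the product in (2) over $q_k^C$ and all the $s_j$. For each of these points $s$, the value $\hat\chi(\bar f,s)$ is the truth value of $\bar b\in s$. Since $s_j$ converges to $q_k^C$, statement (3) follows.

*An extremal counterexample.* Call a pair $\bar q,\bar q'\in\prod_iS_i$ *bad* if $\bar q\approx\bar q'$ and $\hat\chi(\bar q)\ne\hat\chi(\bar q')$. The local types realized by the entries of $\bar a$ and $\bar a'$ form a bad pair. This follows from (E2) and (E1), since each of these local types is definable from the corresponding entry.

Choose a bad pair maximizing $\sum_i\operatorname{rk}q_i$. By (E1), this sum equals $\sum_i\operatorname{rk}q_i'$.

By (E1) and invariance, $\bar q$ is not thin. Apply Lemma 7(6) and distribute the remaining entries. We get a thin closed set $C$ and a partition $[r]=J\sqcup K$ such that
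$$\bar q_J\perp_C\bar q_K,$$
and neither subtuple is contained in $C$.

By (E2), $C\bar q\approx C'\bar q'$ for some $C'$, and $C\equiv C'$ by (E1). After applying an automorphism to $C'\bar q'$, we may assume $C\bar q\approx C\bar q'$. After conjugating $\bar q'$ over $C$, we may also assume $\bar q\perp_C\bar q'$.

We claim that $\bar q'_J\perp_C\bar q'_K$. Otherwise, by Lemma 7(3), some $q_j'$ with $j\in J$ forks over $C$ with some $q_k'$ with $k\in K$. Proposition 10 joins them by a walk avoiding $C$. By (E2) and (E1), such a walk also joins $q_j$ to $q_k$. This contradicts their independence.

*Increasing the rank.* The mixed value $\hat\chi(\bar q'_J,\bar q_K)$ differs from $\hat\chi(\bar q)$ or from $\hat\chi(\bar q')$. Exchanging both $J$ with $K$ and $\bar q$ with $\bar q'$ if necessary, assume
$$\hat\chi(\bar q'_J,\bar q_K)\ne\hat\chi(\bar q_J,\bar q_K).$$
Both $\bar q_J$ and $\bar q_J'$ are independent from $\bar q_K$ over $C$. Stationarity therefore gives $\bar q_J\not\equiv_C\bar q'_J$.

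Finite tuples from $C$ are elements of $C$. So some thin element $c\in C$ satisfies $\bar q_Jc\not\equiv\bar q_J'c$, although $\bar q_Jc\approx\bar q_J'c$. By induction, $|J|+1\ge r$. Hence $K=\{k\}$ for some $k$, and $q_k\notin C$.

Since $q_k^C\in C$, we have $(\bar q_J,q_k^C)\approx(\bar q_J',q_k^C)$. By (3), this pair is bad. By Lemma 6(2), it has a larger rank sum, a contradiction. ∎

**Proposition 12.** Let $X_1,\dots,X_r$ be grid-free on $\mathcal C$, and let $\chi\subseteq X_1\times\dots\times X_r$ be definable. There are a scheme $H$, grid-free on $\mathcal C$ and having the $X_i$ among its vertex classes, and one formula that defines $\chi$ in $H(G)$ for every $G\in\mathcal C$.

*Proof.* For each monster model of $\mathcal C$, Proposition 11 gives a sparse formula $\theta$ and a number $t$ such that the following sentence $\sigma$ holds: "$\theta$ defines $\chi$, and no set or relation used in $\theta$ has a $t$-grid."

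By compactness, finitely many such sentences $\sigma_j$ cover all models of $\mathcal C$. Redefine the sets and relations used in $\theta_j$ to be empty when $\sigma_j$ fails. They are now grid-free on $\mathcal C$. So is $P_j=\{x\in X_1:\sigma_j\}$. The formula $\bigvee_j(P_j(x_1)\wedge\theta_j)$ defines $\chi$ throughout $\mathcal C$.

In this formula, intersect each occurrence of a relation with the product of the ranges of its arguments. Let $H$ have one vertex class for each set over which a variable ranges, and one for each relation occurrence $R$. For each argument position $i$ of $R$, add another copy $R^i$ of $R$. Join each tuple in $R^i$ to its original in $R$ and to its $i$-th entry.

The edge relations are graphs of definable functions on grid-free sets, so $H$ is grid-free. Every atom of the formula is expressed in $H(G)$ by the existence of suitably colored paths from a common vertex. ∎

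Take $X_1=X_2=V$, represented by a single vertex class, and let $\chi$ be adjacency. Proposition 12 gives $H$ and $I$ with $I(H(G))=G$, and Lemma 9 shows that $H(\mathcal C)$ is nowhere dense. **This proves the sparsification conjecture.**

**Lemma 13.** If $X$ is grid-free on $\mathcal C$, then $|X(G)|=O(|V(G)|^{1+\varepsilon})$ for $G\in\mathcal C$ and every $\varepsilon>0$.

*Proof.* Apply Proposition 12 to the relation "$e=[v_1,\dots,v_k]$" on $X\times V\times\dots\times V$. By Lemma 9, it is defined by one formula in a nowhere dense class. Distinct elements $e$ define distinct subsets of $V(G)^k$. Apply (F2) with $A=V(G)$. ∎

## 6. The algorithm

We first evaluate grid-free schemes on inputs that are already nowhere dense. For this we use weak elimination of imaginaries in such graphs, whose model theory was studied in [PZ, I]. We give a direct proof of the uniform version we need.

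**Lemma 14.** Let $\mathcal K$ be nowhere dense and let $X$ be a definable set. There are a constant $c$ and finitely many definable partial maps $g_j:V^{k_j}\to X$, with $k_j\ge0$, such that in every model of $\mathcal K$ each $e\in X$ has between $1$ and $c$ names. Here a *name* of $e$ is a pair $(j,\bar s)$ with $g_j(\bar s)=e$.

*Proof.* By (F1), the preceding sections apply to $\mathcal K$. Fix $e\in X$ in a monster model $\mathbb M$ of $\mathcal K$. Let $B=\operatorname{acl}(e)$, and let $B_0$ be the set of vertices in $B$. Take a Morley sequence $(w_i)$ over $B$ of representatives of $e$.

The graph $\mathbb M$ excludes a biclique, so its edge relation is grid-free and its edges are edges of $\Gamma$. By Proposition 10, no component of $\mathbb M-B_0$ meets both $w_i$ and $w_j$ for $i\ne j$.

Let $\sigma$ be an automorphism fixing $B_0$ pointwise. Let $\mathcal U$ be the finite set of components of $\mathbb M-B_0$ that meet $w_0$. Define $\tau$ as follows.

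- On components in $\mathcal U$, let $\tau=\sigma$.
- On $U\in\sigma\mathcal U\setminus\mathcal U$, let $\tau=\sigma^{-l}$, where $l$ is maximal with $\sigma^{-1}U,\dots,\sigma^{-l}U\in\mathcal U$.
- Elsewhere, let $\tau$ be the identity.

This closes each chain of the partial permutation $\sigma|_{\mathcal U}$ into a cycle. Each piece preserves colors, edges and adjacency to $B_0$, so $\tau$ is an automorphism. It fixes some $w_i$, and therefore fixes $e$. It also agrees with $\sigma$ on $w_0$. Hence $\sigma(e)=\tau(e)=e$.

Thus $e$ is definable from $B_0$. Write $e=g(\bar s)$ with $g$ a definable partial map and $\bar s$ from $B_0$. Since $\bar s\in\operatorname{acl}(e)$, we can restrict $g$ definably so that its fiber over $e$ is finite and still contains $\bar s$. Restrict it further by discarding all larger fibers. Its fibers are now bounded in every model. By compactness, the images of finitely many such maps cover $X$ in every model of $\mathcal K$. ∎

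**Lemma 15.** Let $H$ be a scheme that is grid-free on a nowhere dense class $\mathcal K$. For every $\varepsilon>0$, the graph $H(K)$ can be computed from an $N$-vertex graph $K\in\mathcal K$ in time $O(N^{1+\varepsilon})$.

*Proof.* Apply Lemma 14 to each vertex class of $H$, and tag names with their class. In classes consisting of vertices of $K$, let each vertex name itself. The following are given by finitely many first-order queries on $K$:

- all names, and the names of vertices of each color;
- pairs of names of the same vertex;
- pairs of names of adjacent vertices.

By Lemma 13, $H(K)$ has $O(N^{1+\varepsilon})$ vertices and edges. Each vertex has boundedly many names, so each query has $O(N^{1+\varepsilon})$ answers. List them using (F3). Names are tuples of bounded length, so radix sorting lets us replace every name by the least name of the same vertex, and remove duplicates, within the same time. ∎

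### Proof of Theorem 1, parts 1 and 2

For $U,W\subseteq V(G)$, let $G\langle U,W\rangle$ consist of the edges $uw$ of $G$ with $u\in U$ and $w\in W$, together with their endpoints. Let $\mathcal C^+$ consist of $\mathcal C$ and all nonempty graphs $G\langle U,W\rangle$ with $G\in\mathcal C$. It is transducible from $\mathcal C$, and hence monadically stable.

Fix $H$ and $I$ by applying Proposition 12 to adjacency on $\mathcal C^+$. Lemma 9 gives part 1, and Lemma 13 gives the size bound. It remains to compute $H(G)$. We may assume $\varepsilon<1$.

**Merging.** Let $\mathcal F$ be the class of graphs $F\in\mathcal C^+$, colored with sets $U_1,U_2,W_1,W_2$, such that the four graphs $F_{ij}=F\langle U_i,W_j\rangle$ cover $E(F)$ and each is empty or belongs to $\mathcal C^+$. This class is monadically stable.

For $F\in\mathcal F$, form $K(F)$ as follows. Take $V(F)$ without edges, and disjoint, distinctly colored copies of $H(F_{ij})$ for the nonempty $F_{ij}$. Join each vertex of $F_{ij}$ in $H(F_{ij})$ to the same vertex in $V(F)$.

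By pulling back, $K$ is a scheme that is grid-free on $\mathcal F$. So $\mathcal K=K(\mathcal F)$ is nowhere dense by Lemma 9. A fixed simple interpretation recovers $F$ from $K(F)$, by taking the union of the four interpreted edge sets. Hence $H$ pulls back to a scheme $H'$, grid-free on $\mathcal K$, with $H'(K(F))=H(F)$.

Apply Lemmas 13 and 15 with an exponent $\delta>0$ satisfying $(1+\delta)^2\le1+\varepsilon$. They show that $H(F)$ can be computed from $V(F)$ and the graphs $H(F_{ij})$ in time
$$O(|V(F)|^{1+\varepsilon}).$$
Every merge uses the same class $\mathcal K$, so the constants do not grow when merges are repeated.

**Recursion.** Identify $V(G)$ with a subset of $[2^L]$, where $n\le2^L<2n$. A *block of side $s$* is a pair $(U,W)$ of dyadic intervals of length $s$. It is *active* if $G\langle U,W\rangle$ has an edge.

We compute $H(G\langle U,W\rangle)$ for all active blocks, in order of increasing side. Active blocks of side $1$ are single edges. Each larger one is handled by merging its active quadrants. In the final merge we take $F=G$, including its isolated vertices. This merge costs $O(n^{1+\varepsilon})$.

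The graph of an active block of side $s$ with $m'$ edges has at most $\min\{2s,2m'\}$ vertices. For each $s$, the numbers $m'$ sum to at most $2m$, and there are $O((n/s)^2)$ blocks. So the merges at side $s$, other than the final one, cost
$$O(\min\{ms^\varepsilon,\ n^2s^{\varepsilon-1}\}).$$
Blocks are grouped under their parents by radix sorting, in time linear in $n/s$ and the number of blocks being grouped. We keep each block's vertex list sorted, so identifying and renumbering vertices in a merge takes linear time.

Both displayed bounds form geometric series as $s$ ranges over the powers of two. The total time is $O(\min\{(n+m)n^\varepsilon,n^2\})$. ∎

## 7. The bounded expansion case

*Proof of Theorem 1, part 3.* By [DGP], there are a bounded expansion class $\mathcal B$ transducible from $\mathcal C$ and a simple interpretation producing each $G\in\mathcal C$ from some $K_G\in\mathcal B$. Discard all members of $\mathcal B$ other than the $K_G$. Pull $H$ back to a scheme that is grid-free on $\mathcal B$.

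Name its vertices using Lemma 14, tagging names with their vertex class. Let $S(e)$ be the set of vertices of $K_G$ occurring in names of $e$. Define $K_G^*$ on $V(K_G)$ by making $S(e)\cup S(e')$ a clique whenever $e,e'$ are equal or adjacent in $H(G)$. This is a simple interpretation of $K_G$.

In any monster model of $\mathcal B$, each edge of this interpretation lies in $\operatorname{acl}(ee')$ for a thin pair $(e,e')$. It is therefore thin, and by Lemma 8 it lies in a definable set with no $t$-grid for some $t$. Redefine that set to be empty in graphs where it has a $t$-grid. By compactness, finitely many such sets cover the edges in all models of $\mathcal B$. The bipartite Ramsey theorem now shows that the graphs $K_G^*$ exclude a fixed biclique. By (F4), they have bounded expansion.

Order $V(K_G^*)$ so that each vertex has at most $d$ earlier neighbors, for a constant $d$. If $S(e)\ne\emptyset$, let $\ell(e)$ be the last vertex of the clique $S(e)$. Every name of $e$ uses only $\ell(e)$ and its earlier neighbors. Since a name determines its vertex, the fibers of $\ell$ have size at most a constant $c$. Enlarging $c$, at most $c$ vertices have $S(e)=\emptyset$. Moreover, $\ell$ maps adjacent vertices to equal or adjacent vertices.

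Thus $H(G)$ is a subgraph of the graph obtained from $K_G^*$ by blowing up every vertex into a $c$-clique and adding $c$ universal vertices. These two operations are transductions and preserve bounded expansion by (F5). Hence $\mathcal D$ has bounded expansion.

On a bounded expansion class, taking subgraphs is also a transduction. Choose a star coloring with boundedly many colors. Each pair of colors induces a star forest, in which one extra color marks a leaf of each edge to be deleted. The colors of $H(G)$ can be guessed as well. Therefore $\mathcal D$ is transducible from $\mathcal B$, and hence from $\mathcal C$. ∎

## 8. Existential positive sparsification

*Proof of Theorem 4.* Let $E$ be the reflexive edge relation, and work in a monster model. There is no infinite family $(a_i,b_i)$ with $E(a_i,b_j)\iff i\ne j$. Indeed, reflexivity gives $a_i\ne b_i$, so an infinite subfamily would have disjoint sides and form a co-matching.

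The points of $S_E$ are thin, and we view them as sets of vertices. Every finite membership pattern between points of $S_E$ and vertices is realized by neighborhoods of vertices. So membership has no infinite co-matching either. By stability, strict inclusion chains in $S_E$ have bounded length.

We claim that $q^C\subseteq q$ for every $q\in S_E$ and closed $C$. Suppose $b\in q^C\setminus q$, and take a Morley sequence $(q_k,b_k)$ of $\operatorname{tp}(qb/C)$. Then $b_k\in q^C\setminus q_k$. By Lemma 6(1), $b_k\in q_j$ for all $j\ne k$. This is an infinite co-matching, a contradiction.

Now suppose $E(a,b)$, and choose a longest chain in $S_E$ of the form
$$N[a]=q_0\supsetneq q_1\supsetneq\dots\supsetneq q_l\ni b.$$
Suppose $(q_i,q_{i+1})$ is not thin. Lemma 7(6) gives a closed set $C$ containing neither entry, with $q_i\perp_Cq_{i+1}$. Take a Morley sequence of $\operatorname{tp}(q_i/C)$ independent from $q_{i+1}$ over $C$. Each member contains $q_{i+1}$, so the limit does too. Thus $q_i\supseteq q_i^C\supseteq q_{i+1}$. Both inclusions are strict because $q_i^C\in C$, contradicting maximality.

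Likewise, if $(q_l,b)$ were not thin, Lemmas 7(6) and 6(1) would give $b\in q_l^C\subsetneq q_l$. The pair $(a,q_0)$ is thin because $q_0$ is definable from $a$.

So all consecutive pairs in $a,q_0,\dots,q_l,b$ are thin. By Lemma 8, they lie in grid-free relations between grid-free sets. Shrink these relations so that they imply, respectively, "$q_0$ is the neighborhood of $a$", the displayed inclusions, and "$b\in q_l$". Their composition is contained in $E$ and contains $(a,b)$.

Make the sets and relations empty in graphs where this containment or their grid bounds fail. By compactness, $E$ is, throughout the class, a fixed finite union of such compositions.

Encode the relations by a scheme as in Proposition 12. By Lemma 9, its outputs form a nowhere dense class. The relation $E$ is defined by the existence of one of finitely many colored walks, which is an existential positive condition. Consecutive vertices on these walks lie in different vertex classes, so adding all loops does not change the defined relation. ∎
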